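\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\UC}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pf}{Pf}

\title{Mesoscopic fluctuations given the thinned Circular $\beta$-Ensemble: a phase transition at $\beta=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask what a randomly thinned Circular $\beta$-Ensemble reveals about the fluctuations of the complete ensemble. The answer changes at $\beta=4$, whatever fixed fraction of the points is observed. For $\beta<4$, and in particular for the COE and the CUE, smooth mesoscopic and global linear statistics are asymptotically independent of the observed points. For $\beta>4$ they are not, and even a vanishing fraction of the points carries information on them. This threshold was predicted for weak measurements of Luttinger liquids by a perturbative argument. Our proof needs no small parameter. It rests on a sharp inequality for $\beta=4$ partition functions with an arbitrary weight, and on an exact decomposition of the resolvent into conditionally centered terms.
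\end{abstract}

\section{Introduction and statement of results}

Fix $\beta>0$ and let $x_j=e^{it_j}$, with $t_1,\dots,t_n\in[-\pi,\pi)$, be the points of the Circular $\beta$-Ensemble (C$\beta$E). Their density is proportional to $|\Delta(x)|^\beta=\prod_{j<k}|x_j-x_k|^\beta$. Keep each point independently with probability $\gamma$, and let $S$ be the set of kept points. We regard $S$ as observed and the other points as missing. Our aim is to decide whether $S$ contains information on the \emph{mesoscopic fluctuations of the complete configuration}.

These fluctuations are measured by the linear statistic
\begin{equation}\label{eq:X}
X_n=\sum_{j=1}^n f(n^{1-\alpha}t_j)-\E\sum_{j=1}^n f(n^{1-\alpha}t_j),
\end{equation}
which runs over observed and missing points alike. Either $0<\alpha<1$ and $f\in C_c^\infty(\RR)$, or $\alpha=1$ and $f$ is smooth and $2\pi$-periodic. In both cases $f$ is real. By Johansson \cite{Jo} for $\alpha=1$ and Lambert \cite[Theorems 1.1 and 1.2]{La2} in general,
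\begin{equation}\label{eq:clt}
\E\,e^{\lambda X_n}\to e^{\lambda^2\sigma_f^2/2}\quad(\lambda\in\RR),\qquad
\sigma_f^2=\frac2\beta\int_\RR|\omega||\F f(\omega)|^2\,d\omega .
\end{equation}
Here $\F f(\omega)=\frac1{2\pi}\int f(u)e^{-i\omega u}du$. For $\alpha=1$ the integral in \eqref{eq:clt} becomes a sum over Fourier coefficients.

Thinning entered random matrix theory with Bohigas and Pato \cite{BP1,BP2}, as a model for spectra with missing levels. Berggren and Duits \cite{BD} found what it does to \eqref{eq:clt} for the CUE. If $1-\gamma\sim n^{-\delta}$, the linear statistic of $S$ keeps the random matrix limit for $\alpha<\delta$, obeys a classical CLT for $\alpha>\delta$, and has an infinitely divisible limit for $\alpha=\delta$. Lambert \cite{La1} showed that this transition is universal among $\beta=2$ ensembles. For fixed $\gamma$, therefore, linear statistics of $S$ are dominated by Poisson noise on every mesoscopic scale.

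This leaves open whether thinning destroys the random matrix fluctuations, or only hides them from linear statistics. A nonlinear procedure might locate the missing points from the gaps they leave, especially when $\gamma$ is close to $1$. The best estimate of $X_n$ in mean square is $\E[X_n\mid S]$, so the question concerns the law of the missing points given $S$. For $\beta=2$, conditional laws of this type were studied by Charlier and Claeys \cite{CC} and by Claeys and Glesner \cite{CG}.

The same question arises in quantum physics. The C$\beta$E is the position distribution in the Calogero--Sutherland ground state, a Luttinger liquid with parameter $K=2/\beta$, and $S$ is the outcome of a partial measurement. Garratt, Weinstein and Altman \cite{GWA} predicted that weak density measurements change the large scale fluctuations of a Luttinger liquid for $K<1/2$, but not for $K>1/2$. Their replica argument is perturbative in the strength of the measurement, and at strong coupling they treat two replicas only. See \cite{KMV,NJ} for recent developments, and Garban and Sep\'ulveda \cite{GS} for a related theorem on the planar Gaussian free field.

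Our first result says that for $\beta<4$ the information is destroyed, however few points are missing in proportion.

\begin{theorem}\label{th:below}
Let $0<\beta<4$, $0<\gamma<1$ and $0<\alpha\le1$. Then for every $\eps>0$,
\begin{equation}\label{eq:main}
\Var\big(\E[X_n\mid S]\big)=O\big(n^{-\alpha(1-\beta/4)+\eps}\big).
\end{equation}
Moreover, for every $\lambda\in\RR$,
\[
\E[e^{\lambda X_n}\mid S]\to e^{\lambda^2\sigma_f^2/2}\qquad\text{in }L^1,\text{ as }n\to\infty .
\]
\end{theorem}

The proof is in Section \ref{sec:below}.

\begin{rem}
It follows that the conditional law of $X_n$ given $S$ converges in probability to $N(0,\sigma_f^2)$. So $X_n$ is asymptotically independent of every function of $S$. For example, a random $99\%$ of the eigenvalues of a large Haar unitary matrix says asymptotically nothing about its trace. The theorem is also a quenched CLT for the missing points: they cancel the noise of the observed points, which has size $n^{\alpha/2}$, and what remains is the Gaussian of the complete ensemble.
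\end{rem}

Above $\beta=4$ the conclusion fails, even when most points are missing.

\begin{theorem}\label{th:above}
Let $\beta>4$ and $0<\alpha\le 1$, and suppose that $f$ is not constant. If $\gamma=\gamma_n$ satisfies $\gamma_n n^{\alpha(1-4/\beta)}\to\infty$, in particular if $\gamma$ is fixed, then
\[
\liminf_{n\to\infty}\Var\big(\E[X_n\mid S]\big)>0 .
\]
\end{theorem}

This is proved in Section \ref{sec:above}.

\begin{rem}
The critical case $\beta=4$ is not decided here. We expect asymptotic independence with a logarithmic rate. We also do not claim that the exponent in \eqref{eq:main} is optimal.
\end{rem}

The value $4$ has a simple heuristic explanation. For $\beta>2$ the pair correlation has an oscillating tail of size $r^{-4/\beta}$, as Assiotis \cite{As} recently proved for the Sine$_\beta$ process. The sum of $e^{int_j}$ over a window of $L$ points therefore contains a signal of size $L^{1-2/\beta}$, whose phase records the displacement of the points. This signal exceeds the thinning noise $L^{1/2}$ exactly when $\beta>4$. Theorem \ref{th:above} makes this precise.

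The difficulty in Theorem \ref{th:below} is to exclude all other ways of using $S$ when $\gamma$ is not small. Given $S$, the missing points form a log-gas with a rough random weight, so we need an estimate that holds for \emph{every} weight. Let $dx$ be normalized arc length on the unit circle $\UC$. For a weight $w$ put
\[
\cZ_m[G]=\frac1{m!}\int_{\UC^m}G(y)\,|\Delta(y)|^4\prod_{j=1}^m w(y_j)\,dy_j,\qquad \cZ_m=\cZ_m[1].
\]

\begin{theorem}\label{th:ineq}
For every continuous $w\ge0$ on $\UC$ and every $m\ge0$,
\[
\int_\UC \cZ_m\Big[\prod_{j=1}^m|x-y_j|^2\Big]^2w(x)\,dx\le \cZ_m\,\cZ_{m+1}\prod_{j=1}^m\frac{4j^2}{4j^2-1}\le\frac\pi2\,\cZ_m\,\cZ_{m+1}.
\]
The first inequality is an equality for constant $w$.
\end{theorem}

The Cauchy--Schwarz inequality gives this only with the constant $m+1$. We carry the gain over to all $\beta<4$ by writing the interaction as a mixture of $\beta=4$ interactions. The second ingredient is an exact decomposition of the resolvent into $n$ terms, each of which is centered given the other $n-1$ points. Together they give a differential inequality in $\gamma$, in the spirit of those used in percolation \cite{AB}, and integrating it proves \eqref{eq:main}.

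\subsubsection*{Overview of the rest of the paper}
Section 2 contains a local law and a transport lemma. The lemma relates $\E[X_n\mid S]$ to the effect of a small displacement on the law of $S$. Theorems \ref{th:ineq} and \ref{th:below} are proved in Section 3, and Theorem \ref{th:above} in Section 4.

\section{Preliminaries}

\subsection{Notation}
Throughout,
\[
\theta=\beta/2,\quad L=n^\alpha,\quad \nu=n^{1-\alpha},\quad \rho=1-1/n,\quad \ell=(\log n)^2,\quad\Lambda=(\log n)^{2/3},
\]
and $n$ is large. We write $A\preceq B$ if $A\le C_\eps n^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. The Poisson kernel is $P_a(x)=(1-|a|^2)/|x-a|^2$.

For a finite set $V\subset\UC$ let $\chi_V(z)=\prod_{y\in V}(1-z\bar y)$. We drop the index for the whole configuration, which will have $N=n$ or $N=n-1$ points. Powers of $\chi$ are products of principal branches. With $p_k=\sum_jx_j^k$ we put
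\[
s(z)=-\frac{z\chi'(z)}{\chi(z)}=\sum_{j}\frac{z\bar x_j}{1-z\bar x_j}=\sum_{k\ge1}\bar p_kz^k .
\]
Since $|1-tu|^2-t|1-u|^2=(1-t)(1-t|u|^2)$, we have
\begin{equation}\label{eq:radial}
|\chi(z)|\le t^{-N/2}|\chi(tz)|\qquad\text{if }|z|=1,\ t>0,\quad\text{or if }|z|\le1,\ 0<t\le1 .
\end{equation}

The integrals of Dyson and Morris \cite[Chapter 4]{Fo} give, for $Z_n=\int|\Delta|^{2\theta}$ and $\lambda>0$,
\begin{equation}\label{eq:dyson}
Z_n/Z_{n-1}\asymp n^\theta,\qquad \E|\chi(1)|^{2\lambda}\le Cn^{\lambda^2/\theta}.
\end{equation}
By \eqref{eq:radial} and subharmonicity, $\max_\UC|\chi|^p\le Cn\int|\chi|^pdx$. Hence all moments of $\max_\UC|\chi|$ grow at most polynomially in $n$.

The Fourier coefficients of $f_n(t)=f(\nu t)$ satisfy $|\hat f_n(k)|\le C_K\nu^{-1}(1+|k|/\nu)^{-K}$ for all $K$. Let $c_k$ be any coefficients with this decay, and let $y_k$ be orthogonal random variables. A dyadic decomposition shows that for $p>0$,
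\begin{equation}\label{eq:dyadic}
\sum_{k\le J}\E|y_k|^2\le AJ^p\ \text{ for all }J\ge1
\quad\Longrightarrow\quad
\E\Big|\sum_{k\ge1}c_ky_k\Big|^2\le CA\nu^{p-2}.
\end{equation}
In each application the orthogonality comes from rotation invariance.

\subsection{The loop equation and a local law}
Let $u_j=z\bar x_j/(1-z\bar x_j)$ and $\partial_j=\partial/\partial t_j$. Then $i\partial_ju_j=u_j(1+u_j)$ and $i(u_j-u_k)\cot\frac{t_j-t_k}2=u_j+u_k+2u_ju_k$. Hence
\begin{equation}\label{eq:div}
|\Delta|^{-2\theta}\sum_j i\partial_j\big(u_j|\Delta|^{2\theta}\big)=\theta s(N+s)+(1-\theta)zs' .
\end{equation}
Integration by parts gives the usual loop equation: for smooth $G$,
\begin{equation}\label{eq:loop}
\E\Big[\big(\theta s(N+s)+(1-\theta)zs'\big)G+\sum_ju_j\,i\partial_jG\Big]=0 .
\end{equation}
The next lemma is the circular version of the local law of Bourgade, Mody and Pain \cite{BMP}, and we follow their method.

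\begin{lemma}\label{lem:local}
For $|z|<1$ and $u\ge0$ we have $\PP\big((1-|z|)|s(z)|>u\big)\le Ce^{-cu^2}$.
\end{lemma}

\begin{proof}
Put $\delta=1-|z|$, $h=N+s$ and $\xi=\delta|s|$. Since $N+2\re s=\sum_jP_z(x_j)\ge0$, we have $|h|\ge\max(|s|,N/2)$ and $\sum_j|1-z\bar x_j|^{-2}\le2|h|/\delta$. Therefore $|zs'|\le2|h|/\delta$ and $\sum_j|u_j||\partial_js|\le2|h|/\delta^2$.

Take $G=(sh)^{q-1}(\overline{sh})^q$ in \eqref{eq:loop}, with $q\ge1$ an integer. Under the probability measure $\tilde\PP$ proportional to $|h|^{2q}\,\PP$ we get
\[
\theta\,\tilde\E\xi^{2q}\le2|1-\theta|\,\tilde\E\xi^{2q-1}+8q\,\tilde\E\xi^{2q-2}.
\]
By H\"older's inequality, $\tilde\E\xi^{2q}\le K^{2q}$ with $K=C\sqrt q$. So $\tilde\PP(\xi>9K)\le9^{-2q}$. Let $H=N+9K/\delta$. Then $|h|\le H$ if $\xi\le9K$, and $|h|\ge H/3$ otherwise. It follows that $\PP(\xi>9K)(H/3)^{2q}\le2\cdot9^{-2q}H^{2q}$, that is, $\PP(\xi>9K)\le 2\cdot9^{-q}$.
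\end{proof}

In particular, taking $1-|z|\asymp1/J$ gives
\begin{equation}\label{eq:pk}
\sum_{k\le J}\E|p_k|^2\le CJ^2 .
\end{equation}

Call a configuration of $n$ points \emph{good} if $(1-|z|)|s(z)|\le\Lambda$ for all $|z|\le\rho$. For $n-1$ points we use $\Lambda+1$ instead, so that a good configuration stays good when a point is removed. By Lemma \ref{lem:local} and a union bound over a grid of mesh $n^{-3}$, the probability of not being good is negligible. A good configuration has the following properties, uniformly in $x\in\UC$.

\begin{itemize}
\item[(G1)] $\sum_j(1+n^2|x-x_j|^2)^{-1}\le C\Lambda$. In particular an arc of length $O(1/n)$ contains $O(\Lambda)$ points.
\item[(G2)] If $|z|,|z'|\le\rho$ and their hyperbolic distance is $O(\log\log n)$, then $|\chi(z)|\preceq|\chi(z')|$.
\item[(G3)] At least $\ell/8$ points lie within distance $\ell^2/n$ of $x$.
\end{itemize}

Property (G1) is the bound $\sum_jP_{\rho x}(x_j)\le Cn\Lambda$. For (G2), integrate $|\chi'/\chi|\le C\Lambda/(1-|z|)$ along a geodesic. For (G3), take $z=(1-\ell/n)x$, so that $\sum_jP_z(x_j)\ge n/2$. By (G1) the points farther than $\ell^2/n$ from $x$ contribute $O(\Lambda n/\ell)$ to this sum, and each other point contributes at most $2n/\ell$.

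\begin{lemma}\label{lem:moment}
If $1-|a|\ge\ell^2/n$, then $\E|\chi(a)|^{2\theta}\preceq(1-|a|)^{-\theta}$.
\end{lemma}

\begin{proof}
Let $m(r)=\E|\chi(r)|^{2\theta}$, which is increasing and at least $1$. On good configurations $|\chi(1/2)|\le e^{C\Lambda}$, so $m(1/2)\preceq1$. For $r\ge1/2$, apply \eqref{eq:loop} with $z=r$ and $G=|\chi(r)|^{2\theta}$. We have
\[
\sum_ju_j\,i\partial_jG=\theta G\sum_j(|u_j|^2-u_j^2)=\theta G\Big(\frac{r^2(N+2\re s)}{1-r^2}-rs'+s\Big).
\]
On good configurations, $|s|\le C\Lambda/(1-r)$ and $|s'|\le C\Lambda/(1-r)^2$. The other configurations contribute negligibly. Since $rm'(r)=-2\theta\re\E[sG]$, we obtain
\[
\frac{m'(r)}{m(r)}=\frac{2\theta r}{1-r^2}+O\Big(\frac{\Lambda^2}{n(1-r)^2}\Big).
\]
Integrating from $1/2$ to $|a|$ proves the lemma.
\end{proof}

\subsection{Transport}
Let $\tilde f_n$ be the conjugate function of $f_n$, with Fourier coefficients $-i\,\mathrm{sgn}(k)\hat f_n(k)$. Let $\Phi_\tau$ be the flow of the vector field $v=\tilde f_n/(\theta n)$ on the circle. It moves each point by the order of one spacing. Put $\sigma_n^2=\theta^{-1}\sum_k|k||\hat f_n(k)|^2$, so that $\sigma_n\to\sigma_f$. The following is a version of Johansson's change of variables \cite{Jo}.

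\begin{lemma}\label{lem:transport}
Let $\tau\in\RR$. Uniformly in $\gamma$ and in measurable $F$ with $|F|\le1$,
\begin{align}
\big|\E F(\Phi_\tau S)-\E F(S)\big|&\le|\tau|\,\big\|\E[X_n\mid S]\big\|_2+C_\tau/L,\label{eq:tr1}\\
\big|\E\big[F(\Phi_\tau S)\,e^{\tau X_n-\tau^2\sigma_n^2/2}\big]-\E F(S)\big|&\le C_\tau/L.\label{eq:tr2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal V=\sum_jv(t_j)\partial_j$ and $W=|\Delta|^{-2\theta}\sum_j\partial_j(v(t_j)|\Delta|^{2\theta})$. Comparing coefficients of $z^k$ in \eqref{eq:div} gives
\[
W=X_n+\mathcal E,\qquad\mathcal E=\frac2{\theta n}\re\sum_{k\ge1}\hat f_n(-k)\,y_k,
\]
where $y_k$ is the coefficient of $z^k$ in $\theta s^2+(1-\theta)zs'$. Lemma \ref{lem:local} and Cauchy's formula give $\sum_{k\le J}\E|y_k|^2\le CJ^4$. So $\|\mathcal E\|_2\le C/L$ by \eqref{eq:dyadic}.

Next, $\mathcal VX_n=\sum_j(vf_n')(t_j)$ has mean $-\sigma_n^2$, and the Fourier coefficients of $Lvf_n'$ have the same decay as those of $f_n$. Thus $\mathcal VX_n=-\sigma_n^2+\mathcal E'$ with $\|\mathcal E'\|_2\le C/L$, by \eqref{eq:dyadic} and \eqref{eq:pk}.

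We may assume that $F$ is smooth. Write $G_\tau=e^{\tau X_n-\tau^2\sigma_n^2/2}$. Integration by parts gives
\begin{align*}
\frac d{d\tau}\E F(\Phi_\tau S)&=-\E\big[F(\Phi_\tau S)(X_n+\mathcal E)\big],\\
\frac d{d\tau}\E\big[F(\Phi_\tau S)G_\tau\big]&=-\E\big[F(\Phi_\tau S)G_\tau(\mathcal E+\tau\mathcal E')\big].
\end{align*}
The first identity yields \eqref{eq:tr1}, because $F(\Phi_\tau S)$ is a function of $S$. The second yields \eqref{eq:tr2}, because $\|G_\tau\|_2$ is bounded, locally uniformly in $\tau$, by \eqref{eq:clt}.
\end{proof}

\section{Proof of Theorems \ref{th:below} and \ref{th:ineq}}\label{sec:below}

In this section $0<\theta<2$ and $\kappa=2-\theta$. All estimates are uniform for $\gamma$ in compact subsets of $(0,1)$. Fix a point $a$ with
\[
\delta=1-|a|\in[\ell^2/n,\,1/2],\qquad\text{and put}\qquad\Xi=\theta(1-|a|^2)\,s(a)/a .
\]
The variable $\Xi$ is a linear statistic on the scale $\delta$. Most of the section is devoted to the following estimate.

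\begin{prop}\label{prop:key}
Uniformly in $a$, we have $\E\big|\E[\Xi\mid S]\big|^2\preceq(n\delta)^{-\kappa/2}$.
\end{prop}

\subsection{The inequality for $\beta=4$}

\begin{proof}[Proof of Theorem \ref{th:ineq}]
We may assume $w\not\equiv0$. Put $c_d=\int x^dw\,dx$ and $A_{jk}=(k-j)c_{j+k}$. Let $A^{[m]}$ be the skew matrix with half-integer indices $|j|,|k|\le m-\frac12$, and let $A$ be the one with integer indices $|j|,|k|\le m$. The confluent Vandermonde determinant and de Bruijn's formula \cite{dB} give
\[
\cZ_m=\pm\Pf A^{[m]},\qquad u(x):=\cZ_m\Big[\prod_j|x-y_j|^2\Big]=\pm\sum_{k=-m}^m(-1)^k\Pf(A_{\hat k})\,x^k ,
\]
where $A_{\hat k}$ is $A$ without row and column $k$. Consider the polynomial
\[
D(t)=\det\big((k-j+2t)c_{j+k}\big)_{j,k=-m}^m .
\]

At $t=0$ the matrix is $A$. It is skew of odd order, so its cofactors are $(-1)^{j+k}\Pf(A_{\hat j})\Pf(A_{\hat k})$. Hence
\[
D(0)=0,\qquad D'(0)=2\int u^2w\,dx .
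\]
At $t=\frac12$ the entries are $A_{j-1/2,\,k+1/2}$, so the matrix is $A^{[m+1]}$ without its last row and first column. By Cayley's formula for the minors of a skew matrix of even order,
\[
|D(\tfrac12)|=|\Pf A^{[m+1]}\Pf A^{[m]}|=\cZ_m\cZ_{m+1}.
\]

It remains to locate the zeros of $D$. On $V=\mathrm{span}(x^{-m},\dots,x^m)$ consider the Hermitian forms
\[
\|p\|^2=\int|p|^2w\,dx,\qquad q(p)=\re\int\overline{p(x)}\,xp'(x)\,w\,dx .
\]
After the substitution $j\to-j$, the matrix in $D(t)$ is that of $2(q(p)+t\|p\|^2)$. So $D(t)$ is a constant multiple of $\prod_j(t+\lambda_j)$, where $\lambda_{-m}\le\dots\le\lambda_m$ are the eigenvalues of $q$ relative to $\|\cdot\|^2$. Since $q(\bar p)=-q(p)$, we have $\lambda_{-j}=-\lambda_j$.

Let $\mu_{-m}\le\dots\le\mu_{m-1}$ be the eigenvalues on the hyperplane $V'=\mathrm{span}(x^{-m},\dots,x^{m-1})$. Since $q(xp)=q(p)+\|p\|^2$, the eigenvalues on the hyperplane $xV'\subset V$ are $\mu_j+1$. Cauchy interlacing for both hyperplanes gives $\lambda_j\le\mu_j$ and $\mu_j+1\le\lambda_{j+1}$. (G\'erard and Kappeler \cite{GK} use the shift in a similar way for the Lax operator of the Benjamin--Ono equation.) Therefore $\lambda_j\ge j$ for $j\ge1$, with equality for constant $w$. The theorem now follows from
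\[
D(\tfrac12)=\tfrac12D'(0)\prod_{j=1}^m\Big(1-\frac1{4\lambda_j^2}\Big)
\]
and Wallis' product.
\end{proof}

To reach the mesoscopic scales we use M\"obius covariance. The map $y\mapsto\tilde y=(y-a)/(1-\bar ay)$ satisfies $|\tilde x-\tilde y|^2=|x-y|^2P_a(x)P_a(y)$. Apply Theorem \ref{th:ineq} to the push-forward of $P_a^{-2m}w\,dy$ under this map. With $Y=\{y_1,\dots,y_m\}$, the result is
\begin{equation}\label{eq:moebius}
\int\cZ_m\big[|\chi_Y(x)\chi_Y(a)|^2\big]^2w(x)\,dx\le\frac\pi2\,\cZ_m\big[|\chi_Y(a)|^4\big]\,\cZ_{m+1}.
\end{equation}

\subsection{Extension to $\beta<4$}
Let $S$ be a set of $n-1-m$ points, with $m\ge0$. Write $\E_S$ for the expectation under the C$\beta$E with $n-1$ points, conditioned on $S$. The remaining $m$ points $Y$ have density proportional to $|\Delta(y)|^{2\theta}\prod_jw(y_j)$, where $w=|\chi_S|^{2\theta}$. Inside $\E_S$ we have $\chi=\chi_S\chi_Y$. Put
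\[
\cD=\cD(S)=\int\E_S|\chi(x)|^{2\theta}dx,\qquad\psi_V(z)=\frac{|\chi_V(z)|^2}{|\chi_V(\rho z)|^{\kappa}} .
\]
The function $\psi$ is a substitute for $|\chi|^\theta$. By \eqref{eq:radial} and (G2),
\begin{equation}\label{eq:psi}
\psi_V\le C|\chi_V|^\theta\ \text{ on }|z|\le1,\qquad|\chi|^\theta\preceq\psi\ \text{ on }|z|\le\rho\text{ if the configuration is good}.
\end{equation}

\begin{lemma}\label{lem:half}
For every $S$,
\[
\int\frac{\E_S[\psi(a)\psi(\rho x)]^2}{|x-a|^\kappa}\,dx\le\frac C{m+1}\Big(\frac n\delta\Big)^{\kappa/2}\cD\;\E_S|\chi(a)|^{2\theta}.
\]
\end{lemma}

\begin{proof}
Define
\[
\cY_m[G]=\frac{\rho^{-\kappa\binom m2}}{m!}\int G(y)\,|\Delta(y)|^{2\theta}\prod_jw(y_j)\,dy_j .
\]
Then $\E_SG=\cY_m[G]/\cY_m[1]$ and $\cY_{m+1}[1]/\cY_m[1]\le C\cD/(m+1)$. We first write $\cY_m$ as a mixture of $\beta=4$ partition functions, by a bond expansion and a Gaussian transform.

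Since $|1-\rho x\bar y|^2\ge\rho|x-y|^2$, we have
\[
\rho^{-\kappa}|x-y|^{2\theta}=k(x,y)+b(x,y),\qquad k(x,y)=\frac{|x-y|^4}{|1-\rho x\bar y|^{2\kappa}},\qquad b\ge0 .
\]
Expand the product of $k+b$ over all pairs in $Y$ as a sum over graphs, with $b$ on the edges. Group the graphs by their set $V$ of non-isolated vertices, and put $U=Y\setminus V$. The product becomes
\[
\sum_{V\subset Y}\Omega(V)\prod_{y\in U}\psi_V(y)^2\prod_{\{y,y'\}\subset U}k(y,y'),
\]
where $\Omega(V)\ge0$ depends only on $V$.

Let $\phi$ be the smooth centered Gaussian field on the closed disc with covariance $\E\phi(z)\phi(z')=-2\kappa\log|1-\rho z\bar z'|$. Then
\[
\prod_{\{y,y'\}\subset U}k(y,y')=|\Delta(U)|^4\,\E_\phi\prod_{y\in U}n^{-\kappa}e^{\phi(y)} .
\]
Write $\cZ^W$ for the $\beta=4$ integrals with weight $W=n^{-\kappa}w\,\psi_V^2e^\phi$. We have shown that for symmetric $G$,
\begin{equation}\label{eq:mixture}
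\cY_m[G]=\int_{|V|\le m}\cZ^W_{m-|V|}[G(V\cup\cdot)]\,d\mu(V,\phi).
\end{equation}
Here $\mu$ is the product of the law of $\phi$ and $\sum_l\frac1{l!}\Omega(y_1,\dots,y_l)\prod_jw(y_j)dy_j$. It is a positive measure that does not depend on $m$.

Apply \eqref{eq:moebius} with the weight $W$ and $j=m-|V|$ points. Multiplying by $\psi_V(a)^2e^{\phi(a)}$ and taking square roots gives
\begin{multline*}
\Big\|\psi_V(a)e^{\phi(a)/2}\sqrt{W(x)}\,\cZ^W_j\big[|\chi_U(x)\chi_U(a)|^2\big]\Big\|_{L^2(dx)}\\
\le C\Big(\psi_V(a)^2e^{\phi(a)}\cZ^W_j\big[|\chi_U(a)|^4\big]\Big)^{1/2}\big(\cZ^W_{j+1}\big)^{1/2}.
\end{multline*}
Integrate against $\mu$ over $|V|\le m$. Use Minkowski's inequality on the left and Cauchy--Schwarz on the right.

For $\Theta$ linear in $\phi$, inserting $e^\Theta$ in the Gaussian integral produces the factor $e^{\Var\Theta/2}\prod_{y\in U}e^{\E[\Theta\phi(y)]}$. On the left $\Theta=(\phi(x)+\phi(a))/2$. By \eqref{eq:mixture}, the function inside the norm integrates to
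\[
\sqrt{w(x)}\;n^{-\kappa/4}(1-\rho|a|^2)^{-\kappa/4}\,|1-\rho x\bar a|^{-\kappa/2}\,\cY_m[\psi_Y(x)\psi_Y(a)].
\]
On the right, the first bracket integrates to $(1-\rho|a|^2)^{-\kappa}\cY_m[\psi_Y(a)^2]$, and the second to at most $\cY_{m+1}[1]$. Since $1-\rho|a|^2\ge\delta$, we get
\[
\int\frac{\cY_m[\psi_Y(x)\psi_Y(a)]^2}{|1-\rho x\bar a|^\kappa}\,w(x)\,dx\le C\Big(\frac n\delta\Big)^{\kappa/2}\cY_m[\psi_Y(a)^2]\,\cY_{m+1}[1].
\]

Divide by $\cY_m[1]^2$ and multiply by $\psi_S(a)^2$. By \eqref{eq:psi} we have $\psi_S^2\le Cw$ on $\UC$ and $\psi(a)^2\le C|\chi(a)|^{2\theta}$. So the right-hand side of the lemma bounds the mean over $\UC$ of
\[
z\mapsto|1-\rho z\bar a|^{-\kappa}\,\E_S[\psi(a)\psi(z)]^2 .
\]
This function is the square of an average of moduli of holomorphic functions, so it is subharmonic. Its mean over $|z|=\rho$ therefore obeys the same bound. Finally, $|1-\rho^2x\bar a|\le3|x-a|$.
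\end{proof}

\subsection{A decomposition into conditionally centered terms}
Consider a configuration of $n$ distinct points. For one of its points $x$, let $\chi_*$ be the polynomial of the other $N=n-1$ points. Put
\[
g(z)=\frac{1-|a|^2}{(z-a)^2},\qquad Q(x)=P_a(x)|x-a|^\theta ,
\]
and define
\[
r(x)=-\frac{\chi(a)^\theta}{\Gamma(\theta)\Gamma(2-\theta)}\int_1^\infty(t-1)^{1-\theta}\,\frac\partial{\partial t}\Big[x\,g(tx)\,\chi_*(tx)^{-\theta}\Big]dt .
\]

\begin{lemma}\label{lem:dec}
\begin{itemize}
\item[(i)] Let $J$ be an arc whose endpoints are not in the configuration. Let $\Gamma_J$ be the clockwise boundary of $\{tx:x\in J,\ t\ge\rho\}$. Then
\[
\sum_{x_j\in J}r(x_j)=\frac{\chi(a)^\theta}{2\pi i}\int_{\Gamma_J}g(z)\chi(z)^{-\theta}dz,\qquad\sum_{j=1}^nr(x_j)=\Xi .
\]
\item[(ii)] With the sum running over the other points $y$,
\begin{multline*}
|r(x)||\chi_*(x)|^{2\theta}\le CQ(x)|\chi_*(a)\chi_*(x)|^\theta\\
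\times\int_1^\infty(t-1)^{1-\theta}t^{-N\theta/2}\Big(n+\sum_y\frac1{|1-x\bar y/t|}\Big)dt .
\end{multline*}
Moreover, $\E|r(x_j)|^p\le n^C$ for some $p>1$.
\item[(iii)] Given the other points, $r(x_j)$ has mean zero.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\chi^{-\theta}$ is holomorphic off the rays $x_j[1,\infty)$. Deform $\Gamma_J$ into clockwise loops around the rays it encloses. Let $h$ be holomorphic and decaying near $[1,\infty)$. For $\theta<1$,
\[
\frac1{2\pi i}\oint(1-t)^{-\theta}h\,dt=\frac{\sin\pi\theta}\pi\int_1^\infty(t-1)^{-\theta}h\,dt=-\frac{\int_1^\infty(t-1)^{1-\theta}h'\,dt}{\Gamma(\theta)\Gamma(2-\theta)} .
\]
For fixed $h$ the outer expressions are analytic in $\theta$, so they agree for $0<\theta<2$. This gives the first formula. Summed over a partition of $\UC$, the contours $\Gamma_J$ add up to the positively oriented circle $|z|=\rho$. The residue at $a$ gives the second formula.

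(ii) For distinct $x,y\in\UC$ and $t\ge1$, the principal branches satisfy
\[
|1-x\bar y|^{2\theta}(1-tx\bar y)^{-\theta}=t^{-\theta}(1-y\bar x)^{2\theta}(1-y\bar x/t)^{-\theta}.
\]
Indeed, if $x\bar y=e^{i\varphi}$ with $0<\varphi<2\pi$, then $\arg(1-te^{i\varphi})=\varphi-\pi+\arg(1-e^{-i\varphi}/t)$ and $\arg(1-e^{-i\varphi})=(\pi-\varphi)/2$. Consequently
\begin{equation}\label{eq:anti}
r(x)|\chi_*(x)|^{2\theta}=-\frac{\chi_*(a)^\theta(1-a\bar x)^\theta}{\Gamma(\theta)\Gamma(2-\theta)}\prod_y(1-y\bar x)^{2\theta}\int_1^\infty(t-1)^{1-\theta}H'(t)\,dt,
\end{equation}
where
\[
H(t)=\frac{(1-|a|^2)\,\bar x}{(t-a\bar x)^2}\;t^{-N\theta}\prod_y(1-y\bar x/t)^{-\theta}.
\]
By \eqref{eq:radial}, $|H(t)|\le P_a(x)t^{-N\theta/2}|\chi_*(x)|^{-\theta}$. Also $|H'/H|\le C(n+\sum_y|1-x\bar y/t|^{-1})$. This proves the pointwise bound.

For the moment bound, write
\[
\E|r(x_n)|^p=\frac{Z_{n-1}}{Z_n}\,\E\int|r(x)|^p|\chi_*(x)|^{2\theta}dx,
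\]
where the last expectation is over the C$\beta$E with $n-1$ points. After inserting the pointwise bound, $|\chi_*(x)|$ appears with the power $\theta(2-p)$, which is nonnegative for $p\le2$. The $L^p(dx)$ norm of $|1-x/t|^{-1}$ is $O(1+(t-1)^{1/p-1})$. So any $p\in(1,2]$ with $1-1/p<\kappa$ works.

(iii) The conditional density of $x$ is proportional to $|\chi_*(x)|^{2\theta}$. For each $t>1$, the integrand in \eqref{eq:anti}, together with its prefactor, extends to a holomorphic function of $\bar x$ in the disc. This extension is continuous up to the boundary and vanishes at $\bar x=0$. Its mean over $\UC$ is therefore zero, and (ii) justifies Fubini's theorem.
\end{proof}

\subsection{Estimate of the local terms}
Divide $\UC$ into $n$ equal arcs $I$, with centers $x_I$. Let $\hat I$ be the union of $I$ and the next arc, and let $I^+=\{x\in\UC:|x-x_I|\le\ell^2/n\}$.

For a good configuration, (G1) allows us to choose in each $I$ a point $e_I$ at distance at least $c/(n\Lambda)$ from all $x_j$. We make this choice measurably and without looking at $S$. Let $J_I\subset\hat I$ be the arc from $e_I$ to the next chosen point. Put
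\[
\Xi_I=\sum_{x_j\in J_I}r(x_j),\qquad\Xi_I'=\frac1{1-\gamma}\sum_{x_j\in J_I\setminus S}r(x_j).
\]
Let $\mathcal H$ be the event that the configuration is good and every $I^+$ contains a missing point. By (G3), its complement has negligible probability.

\begin{lemma}\label{lem:Q}
We have
\[
\E\sum_I\E\big[1_{\mathcal H}(|\Xi_I|+|\Xi_I'|)\,\big|\,S\big]^2\preceq(n\delta)^{-\kappa/2}.
\]
\end{lemma}

\begin{proof}
We first show that for a good configuration,
\begin{equation}\label{eq:XiI}
|\Xi_I|\preceq n^{-1}P_a(x_I)\,\big|\chi(a)/\chi(\rho x_I)\big|^\theta .
\end{equation}
We use Lemma \ref{lem:dec}(i). On $\Gamma_{J_I}$ we have $|g|\le CP_a(x_I)$, and (G2) handles the circular part of the contour. On the ray through an endpoint $e$, \eqref{eq:radial} gives $|\chi(te)|\ge t^{n/2}|\chi(e)|$. By (G1) and the choice of $e$,
\[
\log\Big|\frac{\chi(\rho e)}{\chi(e)}\Big|\le\frac12\sum_j\log\Big(1+\frac1{n^2|e-x_j|^2}\Big)\le C\Lambda\log\Lambda .
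\]
Since $\int_\rho^\infty t^{-n\theta/2}dt\le C/n$, this and (G2) prove \eqref{eq:XiI}.

For a point $x$ of a good configuration, put
\[
\xi_I(x)=|\Xi_I|\,1_{I^+}(x)+(1-\gamma)^{-1}|r(x)|\,1_{\hat I}(x),
\]
and put $\xi_I=0$ for other configurations. Then $1_{\mathcal H}(|\Xi_I|+|\Xi'_I|)\le\sum_{x_j\notin S}\xi_I(x_j)$. We claim that with the other $n-1$ points fixed,
\begin{equation}\label{eq:claim}
\int\xi_I(x)|\chi_*(x)|^{2\theta}dx\preceq n^{\theta-1}\int_IQ(x)\,\psi_*(a)\psi_*(\rho x)\,dx .
\end{equation}

We may assume that the other points form a good configuration, since otherwise the left-hand side vanishes. By (G2) and \eqref{eq:psi}, it then suffices to bound the left-hand side by $n^{\theta-2}Q(x_I)|\chi_*(a)\chi_*(\rho x_I)|^\theta$. For $x\in I^+$, \eqref{eq:radial} and (G2) give $|\chi_*(x)|\preceq|\chi_*(\rho x_I)|$.

For the first term of $\xi_I$, use \eqref{eq:XiI} together with
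\[
|\chi(a)|\le2|x_I-a||\chi_*(a)|,\qquad|\chi(\rho x_I)|\ge|\chi_*(\rho x_I)|/n,\qquad|I^+|\preceq1/n .
\]
For the second term, use Lemma \ref{lem:dec}(ii). Each arc of the partition contains $O(\Lambda)$ points, so
\[
\int_{\hat I}\Big(n+\sum_y\frac1{|1-x\bar y/t|}\Big)dx\le C+C\Lambda\int_\UC\frac{dx}{|1-x/t|}\le C\Lambda\log\frac{2t}{t-1}.
\]
The remaining integral over $t$ is $\preceq n^{\theta-2}$. This proves \eqref{eq:claim}.

Now condition on $S$, with $m+1\ge1$ points missing. Singling out one missing point gives
\[
\E\Big[\sum_{x_j\notin S}\xi_I(x_j)\,\Big|\,S\Big]=\frac{m+1}\cD\,\E_S\int\xi_I(x)|\chi_*(x)|^{2\theta}dx .
\]
Insert \eqref{eq:claim}, square, apply Cauchy--Schwarz on each $I$, and sum over $I$. Since $Q(x)^2\le C\delta^\theta|x-a|^{-\kappa}$, Lemma \ref{lem:half} gives
\begin{align*}
\sum_I\E\Big[\sum_{x_j\notin S}\xi_I(x_j)\,\Big|\,S\Big]^2
&\preceq\frac{(m+1)^2}{\cD^2}\,n^{2\theta-3}\int Q(x)^2\,\E_S[\psi(a)\psi(\rho x)]^2dx\\
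&\preceq n^{2\theta-2}\,\delta^\theta\Big(\frac n\delta\Big)^{\kappa/2}\frac{\E_S|\chi(a)|^{2\theta}}\cD .
\end{align*}

For each value of $|S|$, the law of $S$ in the ensemble with $n$ points has density $\cD Z_{n-1}/Z_n$ with respect to its law in the ensemble with $n-1$ points. By \eqref{eq:dyson} and Lemma \ref{lem:moment}, the last fraction has expectation $\preceq n^{-\theta}\delta^{-\theta}$. The total is $n^{\theta-2}(n/\delta)^{\kappa/2}=(n\delta)^{-\kappa/2}$.
\end{proof}

\subsection{A differential inequality in the thinning parameter}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Write $\E[\Xi\mid S]=M(S)$. The function $M$ on finite sets does not depend on $\gamma$, and $|M|\le Cn$. Let
\[
c(\gamma)=\E|M(S)|^2,\qquad D_j=M(S\cup\{x_j\})-M(S\setminus\{x_j\}).
\]
Russo's formula and the orthogonality of martingale increments give
\begin{equation}\label{eq:russo}
c'(\gamma)=\sum_j\E|D_j|^2 .
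\end{equation}

If $x_j$ is missing, then $M(S)$ does not depend on $x_j$. So parts (i) and (iii) of Lemma \ref{lem:dec} give
\[
c(\gamma)=\E\big[\overline{M(S)}\,\Xi\big]=\E\Big[\overline{M(S)}\sum_jr(x_j)\Big(1-\frac{1_{x_j\notin S}}{1-\gamma}\Big)\Big].
\]
By the $L^p$ bound in Lemma \ref{lem:dec}(ii), we may restrict to good configurations at a negligible cost. On these the sum equals $\sum_I(\Xi_I-\Xi_I')$.

Given the configuration and $S\setminus\hat I$, the variable $\Xi_I-\Xi'_I$ has mean zero. In the term with index $I$ we may thus replace $M(S)$ by $M(S)-M(S\setminus\hat I)$, which is still a function of $S$. Next we restrict to $\mathcal H$, again at a negligible cost. Conditioning on $S$ and using Cauchy--Schwarz and Lemma \ref{lem:Q}, we find
\begin{equation}\label{eq:cs}
c(\gamma)\preceq(n\delta)^{-\kappa/4}\Big(\sum_I\E\big|M(S)-M(S\setminus\hat I)\big|^2\Big)^{1/2}+\text{negligible}.
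\end{equation}

To bound the sum, fix a good configuration and $S\setminus\hat I$. The arc $\hat I$ contains $q\le C\Lambda$ points. Let $V_I$ be the variance of $M(S)$ over the thinning of these $q$ points. The Efron--Stein inequality bounds $V_I$ by the conditional expectation of $\sum_{x_j\in\hat I}|D_j|^2$. The value $M(S\setminus\hat I)$ is taken with probability at least $(1-\gamma)^q$. So its squared distance from the mean is at most $(1-\gamma)^{-q}V_I$, and $(1-\gamma)^{-q}\preceq1$. By \eqref{eq:russo},
\[
\sum_I\E\big|M(S)-M(S\setminus\hat I)\big|^2\preceq c'(\gamma)+\text{negligible}.
\]

Fix $\gamma_0<\gamma_1<1$. If $c(\gamma_0)\le1/n$, the claimed bound holds at $\gamma_0$. Otherwise $c\ge1/n$ on $[\gamma_0,\gamma_1]$, because $c$ is increasing. The negligible terms can then be absorbed, and \eqref{eq:cs} becomes
\[
c(\gamma)^2\preceq(n\delta)^{-\kappa/2}\,c'(\gamma),\qquad\gamma_0\le\gamma\le\gamma_1 .
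\]
Dividing by $c^2$ and integrating gives $\gamma_1-\gamma_0\preceq(n\delta)^{-\kappa/2}/c(\gamma_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:below}]
The variables $\E[p_k\mid S]$ are orthogonal. Proposition \ref{prop:key} with $\delta=1/J$ gives
\[
\sum_{k\le J}\E\big|\E[p_k\mid S]\big|^2\preceq J^2(J/n)^{\kappa/2}
\]
for $2\le J\le n/\ell^2$. For larger $J$ the same bound follows from \eqref{eq:pk}. Since $X_n=2\re\sum_{k\ge1}\hat f_n(k)p_k$, \eqref{eq:dyadic} yields
\[
\Var\big(\E[X_n\mid S]\big)\preceq(\nu/n)^{\kappa/2}=L^{-(1-\beta/4)} .
\]
This is \eqref{eq:main}.

Now apply \eqref{eq:tr2} to $F\circ\Phi_{-\lambda}$ with $\tau=\lambda$, and \eqref{eq:tr1} with $\tau=-\lambda$. We obtain
\[
\Big|\E\Big[F(S)\big(e^{\lambda X_n-\lambda^2\sigma_n^2/2}-1\big)\Big]\Big|\le|\lambda|\,\big\|\E[X_n\mid S]\big\|_2+C_\lambda/L .
\]
Taking the supremum over $|F|\le1$ proves the second statement.
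\end{proof}

\section{Proof of Theorem \ref{th:above}}\label{sec:above}

In this section $\eta=1/\theta=2/\beta<1/2$. By \eqref{eq:tr1}, it is enough to find a bounded function of $S$ whose mean changes under the flow. We build it from
\[
R(h)=\frac{L^{\eta-1}}\gamma\sum_{e^{it}\in S}h(\nu t)\,e^{int},\qquad h\in C_c^\infty(\RR).
\]
For $\alpha=1$ we take $h$ supported in $(-\pi,\pi)$.

\subsection{An upper bound}

\begin{lemma}\label{lem:structure}
If $|k-n|\le n/2$, then $\E|p_k|^2\le Cn^{2-2\eta}(1+|k-n|)^{2\eta-1}$.
\end{lemma}

\begin{proof}
We use the expansion of $p_k$ in Jack polynomials and their orthogonality under the C$\beta$E; see \cite[VI.10]{Ma} and \cite{JM}. It gives $\E|p_k|^2=\sum w_\lambda N_\lambda$, summed over the partitions $\lambda$ of $k$ with at most $n$ rows. Here
\begin{gather*}
w_\lambda=\frac{\eta^2k^2}{C_\lambda}\prod_{(i,j)\in\lambda\setminus(1,1)}\big(\eta(j-1)-(i-1)\big)^2,\qquad
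N_\lambda=\prod_{(i,j)\in\lambda}\Big(1+\frac{1-\eta}{n+j\eta-i}\Big),\\
C_\lambda=\prod_{\square\in\lambda}(\eta\,\mathrm{arm}+\mathrm{leg}+1)(\eta\,\mathrm{arm}+\mathrm{leg}+\eta).
\end{gather*}
Let $(\eta)_l$ denote the rising factorial. The norm of $p_k$ in the Jack scalar product, and the Cauchy identity with all power sums equal to $\eta$, give
\begin{equation}\label{eq:jack}
\sum_{\lambda\vdash k}w_\lambda=\eta k,\qquad\sum_{\mu\vdash d}\frac1{C_\mu}\prod_{(i,j)\in\mu}\big(\eta j-(i-1)\big)^2=\frac{(\eta)_d}{d!}.
\end{equation}

Let $l$ be the length of the first column of $\lambda$. All other boxes have $i\le k/2\le3n/4$, so
\[
N_\lambda\le C\Big(\frac n{n-l+1}\Big)^{1-\eta}.
\]
By \eqref{eq:jack}, the partitions with $l\le n/4$ contribute $O(n)$, which is within the claimed bound.

For $l>n/4$, let $\mu$ be $\lambda$ without its first column. That column contributes at least $l!\,(\eta)_l$ to $C_\lambda$. So by \eqref{eq:jack}, the sum of $w_\lambda$ over the partitions with a given $l$ is at most
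\[
\eta^2k^2\,\frac{(l-1)!^2}{l!\,(\eta)_l}\,\frac{(\eta)_{k-l}}{(k-l)!}\le Cn^{1-\eta}(k-l+1)^{\eta-1}.
\]
These partitions contribute at most
\[
Cn^{2-2\eta}\sum_{d\ge1}d^{\eta-1}(d+|k-n|)^{\eta-1}.
\]
Since $\eta<1/2$, the sum is $O((1+|k-n|)^{2\eta-1})$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $h_n\to h$ uniformly with all derivatives, with supports in a fixed compact set. Then
\[
\limsup_{n\to\infty}\E|R(h_n)|^2\le C\int|\F h(\omega)|^2|\omega|^{2\eta-1}d\omega .
\]
For $\alpha=1$, the integral is replaced by $\sum_{k\in\mathbb Z}|\F h(k)|^2(1+|k|)^{2\eta-1}$.
\end{lemma}

\begin{proof}
Given the configuration, the variance of $R(h_n)$ has expectation $O(\gamma^{-1}L^{2\eta-1})$. This tends to zero by the assumption on $\gamma$. The conditional mean is $L^{\eta-1}\sum_k\nu^{-1}\F h_n(k/\nu)\,p_{n+k}$. By orthogonality and Lemma \ref{lem:structure}, its second moment is at most
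\[
\frac C\nu\sum_k|\F h_n(k/\nu)|^2\Big(\frac{1+|k|}\nu\Big)^{2\eta-1}
\]
plus a negligible contribution from $|k|>n/2$. This expression converges to the stated bound.
\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{lem:lower}
Let $h\ge0$ be smooth, not identically zero, and supported in an interval of length $1/2$. Then $\liminf_{n\to\infty}\E|R(h)|>0$.
\end{lemma}

\begin{proof}
We use the model of Killip and Nenciu \cite{KN}, in the form given in \cite{KS}. Let $\mathsf a_j$ be independent and rotation invariant, with $|\mathsf a_j|^2\sim\mathrm{Beta}(1,\theta(j+1))$. Let $\zeta$ be independent and uniform on $\UC$. Define
\[
B_0(z)=z,\qquad B_{j+1}(z)=z\,\frac{B_j(z)-\bar{\mathsf a}_j}{1-\mathsf a_jB_j(z)} .
\]
Then the solutions of $B_{n-1}(z)=\zeta$ form a C$\beta$E.

Write $B_j(e^{it})=e^{i\varphi_j(t)}$. The phase $\varphi_j$ is increasing, and the recursion shows that $\E\varphi_j'=j+1$. Expanding in powers of $\mathsf a_j$ gives
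\[
\E[B_{j+1}\mid\mathsf a_0,\dots,\mathsf a_{j-1}]=\frac{\theta(j+1)}{\theta(j+1)+1}\,zB_j .
\]
Take $J=\lfloor\nu\rfloor-1$. Then $\E[B_{n-1}\mid\mathsf a_0,\dots,\mathsf a_{J-1}]=c_nz^{n-1-J}B_J$ with $c_n\asymp L^{-\eta}$.

Let $H(t)=h(\nu t)e^{int}$. Averaging over $\zeta$ and integrating by parts,
\[
\E_\zeta\Big[\bar\zeta\sum_jH(t_j)\Big]=\int He^{-i\varphi_{n-1}}\varphi_{n-1}'\frac{dt}{2\pi}=-i\int H'e^{-i\varphi_{n-1}}\frac{dt}{2\pi}.
\]
Put $U(t)=e^{i(J+1)t-i\varphi_J(t)}$, and let $\nu t_0$ be the center of the interval that supports $h$. On the support of $H$ we have $\E|U(t)-U(t_0)|\le2(J+1)|t-t_0|\le1/2$. Hence
\begin{align*}
\Big|\E\Big[\overline{\zeta U(t_0)}\sum_jH(t_j)\Big]\Big|
&=c_n\Big|\int\big(nh(\nu t)-i\nu h'(\nu t)\big)\,\E\big[U(t)\overline{U(t_0)}\big]\frac{dt}{2\pi}\Big|\\
&\ge\frac{c_n}{2\pi}\Big(\frac L2\int h-\int|h'|\Big).
\end{align*}
So $\E|\sum_jH(t_j)|\ge cL^{1-\eta}$. The lemma follows by Jensen's inequality, since $L^{\eta-1}\sum_jH(t_j)$ is the conditional mean of $R(h)$ given the configuration.
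\end{proof}

\begin{proof}[Proof of Theorem \ref{th:above}]
The functions $\tilde f_n(u/\nu)$ converge, locally uniformly with all derivatives, to the conjugate function $\tilde f$ of $f$. This function is not constant. Choose $h$ as in Lemma \ref{lem:lower}, supported in an interval on which $\tilde f'\ne0$. By Lemmas \ref{lem:upper} and \ref{lem:lower} there are $c,K>0$ such that $F(S)=\min(|R(h)|/K,1)$ satisfies $\E F(S)\ge2c$ for large $n$.

In the variable $u=\nu t$, the flow $\Phi_\tau$ has velocity $\tilde f_n(u/\nu)/(\theta L)$. Hence $n(\Phi_\tau(t)-t)\to\tau\tilde f(u)/\theta$, locally uniformly with all derivatives in $u$. It follows that $R(h)$ evaluated at $\Phi_\tau S$ equals $R(h_n)$ evaluated at $S$, where
\[
h_n\to h_\tau:=he^{i\tau\tilde f/\theta}
\]
in the sense of Lemma \ref{lem:upper}.

As $\tau\to\infty$, the $L^2$ norm of $h_\tau$ stays constant, while $\F h_\tau\to0$ uniformly on bounded sets by non-stationary phase. The weight in Lemma \ref{lem:upper} is locally integrable and tends to zero at infinity. So the bound in that lemma tends to zero as $\tau\to\infty$. We can therefore fix $\tau>0$ such that $\E F(\Phi_\tau S)\le c$ for large $n$. By \eqref{eq:tr1},
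\[
\liminf_{n\to\infty}\big\|\E[X_n\mid S]\big\|_2\ge c/\tau>0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} M. Aizenman and D. Barsky, Sharpness of the phase transition in percolation models, Comm. Math. Phys. 108 (1987).
\bibitem{As} T. Assiotis, BKT transition for Sine$_\beta$, arXiv:2610.13484.
\bibitem{BD} T. Berggren and M. Duits, Mesoscopic fluctuations for the thinned Circular Unitary Ensemble, Math. Phys. Anal. Geom. 20 (2017).
\bibitem{BP1} O. Bohigas and M. P. Pato, Missing levels in correlated spectra, Phys. Lett. B 595 (2004).
\bibitem{BP2} O. Bohigas and M. P. Pato, Randomly incomplete spectra and intermediate statistics, Phys. Rev. E 74 (2006).
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, Comm. Math. Phys. 390 (2022).
\bibitem{dB} N. G. de Bruijn, On some multiple integrals involving determinants, J. Indian Math. Soc. 19 (1955).
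\bibitem{CC} C. Charlier and T. Claeys, Thinning and conditioning of the Circular Unitary Ensemble, arXiv:1604.08399.
\bibitem{CG} T. Claeys and G. Glesner, Determinantal point processes conditioned on randomly incomplete configurations, arXiv:2112.10642.
\bibitem{Fo} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton University Press, 2010.
\bibitem{GS} C. Garban and A. Sep\'ulveda, Statistical reconstruction of the GFF and KT transition, J. Eur. Math. Soc. 26 (2024).
\bibitem{GWA} S. J. Garratt, Z. Weinstein and E. Altman, Measurements conspire nonlocally to restructure critical quantum states, Phys. Rev. X 13 (2023).
\bibitem{GK} P. G\'erard and T. Kappeler, On the integrability of the Benjamin--Ono equation on the torus, Comm. Pure Appl. Math. 74 (2021).
\bibitem{JM} T. Jiang and S. Matsumoto, Moments of traces of circular beta-ensembles, Ann. Probab. 43 (2015).
\bibitem{Jo} K. Johansson, On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations, Bull. Sci. Math. 112 (1988).
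\bibitem{KMV} K. Khanna, S. Murciano and R. Vasseur, Theory of measurement-altered criticality, arXiv:2608.05289.
\bibitem{KN} R. Killip and I. Nenciu, Matrix models for circular ensembles, Int. Math. Res. Not. (2004).
\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, Duke Math. J. 146 (2009).
\bibitem{La1} G. Lambert, Incomplete determinantal processes: from random matrix to Poisson statistics, arXiv:1612.00806.
\bibitem{La2} G. Lambert, Mesoscopic central limit theorem for the circular $\beta$-ensembles and applications, Electron. J. Probab. 26 (2021), arXiv:1902.06611.
\bibitem{Ma} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{NJ} A. Nahum and J. L. Jacobsen, Bayesian critical points in classical lattice models, arXiv:2504.01264.
\end{thebibliography}

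\end{document}
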